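\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\per}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Pp}{\mathcal{P}_\perp}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Plane time-periodic Navier--Stokes flows of arbitrary size: limit at infinity, wake and existence}
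\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every time-periodic solution to the Navier--Stokes equations in a plane exterior domain with finite Dirichlet integral is shown to converge uniformly at spatial infinity. If the limit has non-zero time mean, the far field is a steady Oseen wake determined by the mean force, and the purely periodic part is a potential flow to leading order. No smallness, symmetry or decay is assumed. The same estimates yield time-periodic solutions for arbitrarily large data. In the whole plane their limit can be prescribed if it is large, or if it vanishes together with the total force.
\end{abstract}

\section{Introduction}

This paper concerns plane time-periodic solutions to the Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p&=f&&\text{in }\T\times\Omega,\\
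\Div u&=0&&\text{in }\T\times\Omega,
\end{aligned}\right.
\end{equation}
that dissipate a finite amount of energy per period:
\begin{equation}\label{Dir}
\int_\T\int_\Omega|\nabla u|^2\dd x\dd t<\infty .
\end{equation}
Here $\T=\R/\per\mathbb Z$, the set $\Omega$ is $\R^2$ or an exterior domain, and $f$ has compact support. The model example is periodic vortex shedding behind a cylinder. It occurs only above a critical Reynolds number, so a theory for small data does not describe it. In two dimensions \eqref{Dir} does not control the size of $u$ at infinity, and the first question is whether $u$ has a limit at all.

For steady flows this question goes back to \textsc{Leray} \cite{Leray}. After work of \textsc{Gilbarg} and \textsc{Weinberger} \cite{GW} and \textsc{Amick} \cite{Amick}, it was settled by \textsc{Korobkov}, \textsc{Pileckas} and \textsc{Russo} \cite{KPR}. A steady flow with non-zero limit has an Oseen wake, by results of \textsc{Smith} \cite{Smith}, \textsc{Galdi} and \textsc{Sohr} \cite{GS} and \textsc{Sazonov} \cite{Sazonov}. \textsc{Guillod}, \textsc{Korobkov} and \textsc{Ren} \cite{GKR} found quantitative versions of the convergence theorem (see also \cite{KZ}) and used them to construct steady flows in $\R^2$ for large forces. The proofs in \cite{Amick,KPR,GKR} depend on level sets of the vorticity or of the Bernoulli pressure, and on a maximum principle for the latter that fails for unsteady flows.

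For time-periodic flows in three dimensions the far field was determined by \textsc{Galdi} and \textsc{Kyed} \cite{GK} and by \textsc{Eiter} \cite{Eiter}, who expanded the steady-state and the purely periodic part separately. The vorticity was treated in \cite{EG}. The plane results known to us are perturbative. \textsc{Galdi} constructed solutions with non-zero mean velocity at infinity for small data \cite{Galdi13a,Galdi13b} and near a bifurcation point \cite{Galdi16}. \textsc{Van Baalen} \cite{vB} obtained downstream expansions for a class of solutions in a half-plane. For zero velocity at infinity, \textsc{Fujii} \cite{Fujii} showed that the small-data theory fails in critical Besov spaces.

We prove three theorems without restriction on the size of the flow. Theorem \ref{thm:limit} states that \eqref{Dir} implies uniform convergence of $u$ at infinity. Theorem \ref{thm:exp} gives separate expansions of the steady-state and purely periodic parts. For flow past a fixed obstacle with limit $\lambda e_1$, $\lambda>0$, it yields, at every Reynolds number,
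\begin{equation}\label{wake}
u(t,x)=\lambda e_1-\frac{F_1}{\sqrt{4\pi\lambda|x|}}\,e^{-\lambda(|x|-x_1)/2}\,e_1+O(|x|^{-1+\eps}),
\end{equation}
where $F_1>0$ is the mean drag. The oscillating parts of velocity and vorticity are then $O(|x|^{-2})$ and $O(|x|^{-3})$. Theorem \ref{thm:ex} provides solutions for arbitrarily large data. In $\R^2$ it identifies their limit in the two situations in which \cite{GKR} does so for steady flows. We do not prescribe the limit in a general exterior domain; for large data this is open also in the steady case.

The main new tool is Proposition \ref{prop:ann}, which bounds the total variation of the circular means of the velocity. It follows from Kato's inequality for the vorticity, tested with a polar angle in which one coordinate is replaced by the stream function. It uses neither level sets nor the Bernoulli pressure.

Section \ref{sec:not} fixes the notation, and Section \ref{sec:fund} contains estimates for the fundamental solutions. The main theorems are stated and proved in Section \ref{sec:main}.

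\section{Notation}\label{sec:not}

We write $B_R(x)$, $B^R(x)$ and $B_{r,R}(x)$ for the disc, its exterior and the annulus centered at $x$, and omit $x$ if $x=0$. Further, $S_R=\partial B_R$ and $A_R=B_{R,2R}$. We set
\[
x^\perp=(-x_2,x_1),\quad \nabla^\perp=(-\partial_2,\partial_1),\quad s(x)=|x|-x_1,\quad K(x)=\frac{x^\perp}{2\pi|x|^2},
\]
and $(\Div N)_j=\partial_kN_{jk}$ for matrix fields. Note that $x_2^2\le2|x|s(x)$. We fix a smooth radial function $\chi$ with $\chi=0$ on $B_4$ and $\chi=1$ on $B^5$.

The measure on $\T$ has mass one, $\PP g=\int_\T g\dd t$ and $\Pp g=g-\PP g$. For a velocity field $u$ we always write
\[
v=\PP u,\quad w=\Pp u,\quad \omega=\curl u=\partial_1u_2-\partial_2u_1,\quad\omega_0=\PP\omega,\quad\omega_\perp=\Pp\omega .
\]
The flux $\Phi(t)=\int_{S_R}u\cdot n\dd S$, with $n=x/|x|$, is independent of large $R$. Pointwise bounds are uniform in $t$ outside a null set.

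We write $g\prec|x|^{-a}$ if $g=O(|x|^{-a+\eps})$ as $|x|\to\infty$ for every $\eps>0$. We write $g\in\cW_a$ if for every $\eps>0$ there is $\kappa>0$ with $g=O(|x|^{-a+\eps}e^{-\kappa s(x)})$. The following standard facts are used repeatedly.

\begin{enumerate}[(F1)]
\item The means of $g$ over two discs, annuli or circles whose sizes are comparable, and whose distance is at most of that order, differ by at most $C\norm{\nabla g}_2$. The norm is taken over a connected neighborhood of that size. We call the iteration of this estimate \emph{chaining}.
\item If $\Div h=\curl h=0$, then $h_1-ih_2$ is holomorphic in $z=x_1+ix_2$. If such a field tends to $0$ at infinity, it is $O(|x|^{-1})$.
\item Let $u$ be solenoidal and locally bounded, and let $g$ be a continuous time-periodic subsolution of $\partial_t+u\cdot\nabla-\Delta$. If $g\ge0$, then
\[
g(t,x)\le C(\per)\bigl(1+\norm{u}_{L^\infty(\T;L^4(B_{1/2}(x)))}\bigr)^4\norm{g}_{L^2(\T\times B_{1/2}(x))}.
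\]
This is the local maximum estimate \cite[Chapter III]{LSU} on cylinders of radius comparable to $(1+\norm u)^{-2}$. Moreover, if $g\le0$ on the boundary of a spatial domain and $\limsup_{|x|\to\infty}g\le0$, then $g\le0$ in that domain, as one sees by testing with $(g-\eps)_+$.
\item If $m\ge0$ is bounded and $m(2R)\le CR^{-a}+o(1)m(R)$ as $R\to\infty$, then $m(R)=O(R^{-a})$.
\end{enumerate}

\section{The fundamental solutions}\label{sec:fund}

For $\lambda>0$ the fundamental solution of $-\Delta+\lambda\partial_1$ is
\[
G_0(x)=\frac1{2\pi}e^{\lambda x_1/2}K_0\Bigl(\frac{\lambda|x|}2\Bigr)
=\frac{e^{-\lambda s(x)/2}}{\sqrt{4\pi\lambda|x|}}\bigl(1+O(|x|^{-1})\bigr),
\]
where $K_0$ is the modified Bessel function. With $\Psi=G_0+\frac1{2\pi}\log|x|$, the steady-state Oseen tensor $\Gamma_0$ is given by
\[
\Gamma_0e_1=G_0e_1-\lambda^{-1}\nabla\Psi,\qquad\Gamma_0e_2=\lambda^{-1}\nabla^\perp\Psi;
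\]
see \cite[Section VII.3]{GaldiBook}. Thus $\curl(\Gamma_0e_1)=-\partial_2G_0$ and $\Gamma_0=G_0\,e_1\otimes e_1+O(|x|^{-1})$. Near the origin $|\nabla G_0|+|\nabla\Gamma_0|\le C|x|^{-1}$. For $0<\kappa<\lambda/2$ the expansion of $K_0$ gives
\begin{equation}\label{G0}
|\partial_1^i\partial_2^jG_0(x)|\le C|x|^{-1/2-i-j/2}e^{-\kappa s(x)}\qquad(|x|\ge1).
\end{equation}
We call $\partial_2G_0$ and $\partial_2\Gamma_{0,11}$ kernels of \emph{type I}. The kernels of \emph{type II} are $\partial_1G_0$ and all other first derivatives of entries of $\Gamma_0$.

\begin{lem}\label{lem:conv}
Let $g$ be locally bounded on $\R^2$, and let $E$ be a kernel of type I or II.
\begin{enumerate}[(i)]
\item If $g\in\cW_a$ with $\frac12<a\le\frac32$, then $E*g\prec|x|^{1/2-a}$ for type I, $E*g\prec|x|^{-a}$ for type II, and $K*g\prec|x|^{1/2-a}$.
\item If $g\prec|x|^{-2}$, then $E*g\prec|x|^{-1}$.
\item If $g\in\cW_2$, then $\partial_2G_0*g-(\int g)\,\partial_2G_0\prec|x|^{-3/2}$.
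\item If $g=g'+g''$ with $g'\in\cW_1$ and $g''\prec|x|^{-2}$, then $E*g\prec|x|^{-3/2}$ in each sector $s(x)\ge\vartheta|x|$, $\vartheta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|x|=2R\ge4$ we have
\begin{equation}\label{split}
|E*g(x)|\le\sup_{B^R}|E|\,\norm g_{L^1(B_R)}+\sum_{\rho=2^jR,\ j\ge0}\norm E_{L^1(B_{4\rho})}\sup_{A_\rho}|g| .
\end{equation}
By \eqref{G0}, the quantities $\sup_{B^R}|E|$ and $\norm E_{L^1(B_R)}$ are $O(R^{-1})$ and $O(R^{1/2})$ for type I, and $O(R^{-3/2})$ and $O(\log R)$ for type II. Also $\int_{A_R}e^{-\kappa s}\le CR^{3/2}$. This proves (ii), and (i) for $E$. For $K$ we use the same splitting together with
\[
\int_{A_\rho}|x-y|^{-1}e^{-\kappa y_2^2/(4\rho)}\dd y\le C\rho^{1/2}\log\rho .
\]

In (iii), the sum in \eqref{split} and the term $\partial_2G_0(x)\int_{B^R}g$ are $\prec|x|^{-3/2}$. For $y\in B_R$ we use
$|\partial_2G_0(x-y)-\partial_2G_0(x)|\le C(|y_1|R^{-2}+|y_2|R^{-3/2})$, where $\int_{B_R}|y_1g|\le CR^{1/2+\eps}$ and $\int_{B_R}|y_2g|\le CR^\eps$.

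In (iv), let $\rho=\max\{|x|,|y|\}$. Then $s(y)+s(x-y)\ge\max\{s(x),2|y|-2|x|\}\ge c\rho$. Hence $|g(y)|\le C\rho^{-2+\eps}$ or $|E(x-y)|\le C\rho^{-2}$. In both cases the other factor has integral $O(\rho^{1/2+\eps})$ over a dyadic range of $\rho$. Summation proves (iv).
\end{proof}

Next let $\lambda\ge0$ and $L=\partial_t-\Delta+\lambda\partial_1$. The symbol of $L$ has no zero at non-zero time frequency. Hence a tempered distribution $g$ on $\T\times\R^2$ with $\PP g=0$ and $Lg=0$ vanishes. Estimates of the following kind are due to \cite{EK,EG}; we include a short proof.

\begin{lem}\label{lem:per}
There are $c>0$ and a function $G_\perp$ with $\PP G_\perp=0$, $LG_\perp=\Pp\delta$ and
\[
e^{c|x|}(|G_\perp|+|\nabla G_\perp|)\in L^1(\T\times\R^2).
\]
The kernels $\cK_{jk}=\partial_j\partial_k(K*_{\R^2}G_\perp)$ belong to $L^1(\T\times\R^2)$ and are bounded by $C|x|^{-3}$ for $|x|\ge2$.
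\end{lem}

\begin{proof}
Let $g=(4\pi t)^{-1}e^{-|x-\lambda te_1|^2/4t}$ for $0<t<\per$. Let $\theta(t)$ be smooth, equal to $1$ near $0$ and to $0$ near $\per$. Set
$G_\perp=\per\Pp(\theta g)-\per L^{-1}\Pp(\theta'g)$.
At non-zero time frequencies the symbol of $L$ is bounded away from zero in a fixed tube $|\operatorname{Im}\xi|\le2c$. Since $\theta'g$ is smooth with Gaussian decay, a shift of contour shows that the second term and all its derivatives are $O(e^{-2c|x|})$. This gives the first assertion.

It also shows that $\nabla G_\perp\in L^{5/4}$, that $G_\perp\in L^\infty(\T;L^1)$, and that all spatial derivatives of $G_\perp$ decay exponentially for $|x|\ge1$, uniformly in $t$. The first property and the Calder\'on--Zygmund inequality give $\cK_{jk}\in L^{5/4}$. The other two give the pointwise bound, if we split $G_\perp$ with a cut-off function at radius $|x|/2$ and put the derivatives on $K$ in the inner part.
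\end{proof}

\section{Main results}\label{sec:main}

The first two theorems concern only a neighborhood of infinity.

\begin{defn}\label{def}
A locally bounded solenoidal field $u\colon\T\times B^{R_0}\to\R^2$ is a \emph{$D$-solution} if $\nabla u\in L^2(\T\times B^{R_0})$ and
\[
\int_\T\int\bigl[u\cdot\partial_t\varphi+u\cdot\Delta\varphi+(u\otimes u):\nabla\varphi\bigr]\dd x\dd t=0
\]
for all solenoidal $\varphi\in C_0^\infty(\T\times B^{R_0})^2$.
\end{defn}

\begin{rem}\label{rem:frame}
By \textsc{Serrin}'s theorem \cite{Serrin}, all spatial derivatives of $u$ are locally bounded. Hence $\omega$ is locally Lipschitz and $v$ is smooth. There is a smooth mean pressure $p_0$ with $-\Delta v+\Div\PP(u\otimes u)+\nabla p_0=0$.

If $X\colon\T\to\R^2$ is Lipschitz, then $u(t,x+X(t))-X'(t)$ is again a $D$-solution. So a limit at infinity may depend on time, and this change of frame replaces it by its time mean.
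\end{rem}

\begin{thm}\label{thm:limit}
For every $D$-solution $u$ there is $U\in L^\infty(\T)^2$ such that
\[
\lim_{R\to\infty}\norm{u-U}_{L^\infty(\T\times B^R)}=0 .
\]
\end{thm}

After a change of frame and a rotation we have $U=\lambda e_1$ with a constant $\lambda\ge0$. The \emph{mean force}
\[
F=\int_{S_R}\bigl[\nabla v+\nabla v^\top-p_0I-\PP\bigl((u-U)\otimes u\bigr)\bigr]n\dd S
\]
does not depend on $R$.

\begin{thm}\label{thm:exp}
Let $u$ be a $D$-solution with limit $U=\lambda e_1$, $\lambda\ge0$. Let $k=2$ if $\Phi$ is constant, and $k=1$ otherwise. Then there is $a\in L^\infty(\T;\mathbb C)$, equal to $\Pp\Phi/2\pi$ if $k=1$, such that
\begin{equation}\label{expw}
w_1-iw_2=\frac{a(t)}{(x_1+ix_2)^k}+\mathscr R_\perp(t,x),\qquad\mathscr R_\perp=o(|x|^{-k}).
\end{equation}
If $\lambda>0$, then $\mathscr R_\perp=O(|x|^{-k-1/2})$ and
\begin{equation}\label{expv}
v(x)=U-\Gamma_0(x)F+\frac{\PP\Phi}{2\pi}\frac{x}{|x|^2}+\mathscr R_0(x),
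\end{equation}
where $\mathscr R_0\prec|x|^{-1}$, and $\mathscr R_0\prec|x|^{-3/2}$ in each sector $s(x)\ge\vartheta|x|$, $\vartheta>0$. Moreover, in this case
\begin{equation}\label{expom}
\omega_0-F_1\partial_2G_0\prec|x|^{-3/2},\qquad
\omega=O\bigl(|x|^{-1}e^{-\kappa s(x)}\bigr),\qquad
\omega_\perp=O\bigl(|x|^{-k-1}e^{-\kappa's(x)}\bigr)
\end{equation}
for every $\kappa<\lambda/2$ and some $\kappa'>0$.
\end{thm}

\begin{rem}
For $\lambda=0$ no universal algebraic rate holds for $v$, as Hamel's steady spirals show; see \cite[Chapter XII]{GaldiBook}. For flow past a fixed obstacle with $\lambda>0$ we have $F_1>0$ by Remark \ref{rem:drag}, so the rate $|x|^{-1/2}$ in \eqref{wake} is exact.
\end{rem}

By a \emph{weak solution} to \eqref{NS} we mean a solenoidal field that satisfies \eqref{Dir}, belongs to $L^\infty(\T;L^2(\Omega\cap B_R))$ for all $R$, and solves \eqref{NS} against solenoidal test functions.

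\begin{thm}\label{thm:ex}
Let $\Omega$ be $\R^2$ or a smooth exterior domain, and let $f\in C_0^\infty(\T\times\R^2)^2$. Let $u_*\in C^\infty(\T\times\partial\Omega)^2$ have zero flux through each component of $\partial\Omega$ at all times.
\begin{enumerate}[(i)]
\item There is a weak solution to \eqref{NS} with $u=u_*$ on $\T\times\partial\Omega$ that is a $D$-solution near infinity and converges uniformly to a constant $U_0$. If $\Omega=-\Omega$ and $f,u_*$ are odd in $x$, one can achieve $U_0=0$.
\item If $\Omega=\R^2$ and $\int_\T\int_{\R^2}f=0$, one can achieve $U_0=0$.
\item If $\Omega=\R^2$, there is $\lambda_0(f,\per)$ such that $U_0$ can be any vector of length at least $\lambda_0$.
\end{enumerate}
\end{thm}

\subsection{The limit at infinity}

By scaling we may take $R_0=1/2$. With a view to Theorem \ref{thm:ex}, we allow a damping term in this subsection. Thus $u$ has the regularity of a $D$-solution and solves
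\begin{equation}\label{damped}
\partial_tu-\Delta u+u\cdot\nabla u+\mu(u-U)+\nabla p=0\quad\text{in }\T\times B^{1/2}
\end{equation}
with constants $\mu\in[0,1]$ and $U\in\R^2$. Then
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega-\Delta\omega+\mu\omega=0,\qquad
\partial_t|\omega|+\Div(u|\omega|)-\Delta|\omega|\le0,
\end{equation}
where the second relation is Kato's inequality. Since $u\cdot\nabla u=\omega u^\perp+\frac12\nabla|u|^2$ and $\Delta u=\nabla^\perp\omega$, the time mean of \eqref{damped} shows that
\begin{equation}\label{J}
J^\perp+\mu(v-U)\ \text{ is a gradient, where }\ J=\PP(\omega u)-\nabla\omega_0 .
\end{equation}
Let $M\ge2+\norm{\nabla u}_{L^2(\T\times B^1)}+\norm u_{L^\infty(\T;L^2(B_{1,8}))}$. We write $X\lesssim Y$ if $X\le CM^CY$ with $C=C(\per)$.

\begin{lem}\label{lem:pre}
There is $U_\perp\in L^\infty(\T)^2$ with $\PP U_\perp=0$ such that for $|x|\ge7$ and $R\ge2$
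\[
|u|\lesssim\log|x|,\qquad|\omega|+|w-U_\perp|\lesssim|x|^{-1/10},\qquad\norm{\nabla\omega}_{L^2(\T\times A_R)}\lesssim R^{-1/4}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: enstrophy.} Let $\eta$ be a cut-off function at scale $R$ that equals $1$ on $A_R$ and is supported in $A^*=B_{R/2,4R}$. For $\zeta=\eta^2\omega$ we have
\begin{equation}\label{enst}
\frac12\frac{\mathrm d}{\mathrm dt}\norm\zeta_2^2+\norm{\nabla\zeta}_2^2\le\int\omega^2|\nabla\eta^2|^2+2\int\omega^2\eta^3u\cdot\nabla\eta .
\end{equation}
Let $m(t)$ be the mean of $u$ over $A^*$ and $e(t)=\norm{\nabla u(t)}_{L^2(A^*)}$. Chaining gives $\norm m_{L^2(\T)}\lesssim\log R$, and $\norm{u-m}_{L^4(A^*)}\le CR^{1/2}e$. We have $\omega^2\eta^3=|\zeta|^{3/2}|\omega|^{1/2}$ and $\norm\zeta_3^{3/2}\le C\norm\zeta_2\norm{\nabla\zeta}_2^{1/2}$. Hence the right-hand side of \eqref{enst} is at most
\[
C\bigl(R^{-2}e^2+R^{-1}|m|e\norm\zeta_2+R^{-1/2}e^{3/2}\norm\zeta_2\norm{\nabla\zeta}_2^{1/2}\bigr).
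\]
Let $I$ be the time integral of this expression, $Y=\sup_t\norm\zeta_2$ and $Z=\norm{\nabla\zeta}_{L^2(\T\times\R^2)}$. By periodicity and H\"older's inequality,
\[
Z^2\le I,\qquad Y^2\le C\norm e_{L^2(\T)}^2+CI,\qquad I\lesssim R^{-1/2}(1+Y+YZ^{1/2}).
\]
Young's inequality gives $Y+Z\lesssim1$, and therefore $I\lesssim R^{-1/2}$. We obtain $Z\lesssim R^{-1/4}$ and $\norm\omega_{L^4(\T\times A_R)}\le C(YZ)^{1/2}\lesssim R^{-1/8}$. Summing $Y^2$ over dyadic $R$ yields $\norm\omega_{L^\infty(\T;L^2(B^2))}\lesssim1$.

\emph{Step 2: pointwise bounds.} The identity $\norm{\nabla h}_2^2=\norm{\Div h}_2^2+\norm{\curl h}_2^2$ for $h=\chi(2\,\cdot)u(t)$ gives $\norm{\nabla u}_{L^\infty(\T;L^2(B^3))}\lesssim1$. By chaining, $\norm u_{L^\infty(\T;L^4(B_1(x)))}\lesssim\log|x|$ for $|x|\ge4$, and the same holds for discs of radius $1/2$ if $|x|\ge7/2$. Now (F3) gives $|\omega|\lesssim|x|^{-1/9}$ for $|x|\ge7/2$. The interior estimate for the div-curl system then gives $|u|\lesssim\log|x|$ for $|x|\ge4$.

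\emph{Step 3: the purely periodic part.} The operator $\cI=(\partial_t+\mu)^{-1}\Pp$ is bounded on $L^\infty(\T)$ uniformly in $\mu$, and \eqref{vort} gives $\omega_\perp=\Delta\cI\omega-\Div\cI(u\omega)$. With a radial cut-off function write $K=K'+K''$, where $K'$ is supported in $B_1$ and $K''$ is smooth. Both parts are solenoidal, and $\curl K''=\delta-\curl K'$ is supported in $B_1$. Hence
\[
W=K'*(\chi\omega_\perp)+\Delta K''*(\chi\cI\omega)-\partial_jK''*\bigl(\chi\cI(u_j\omega)\bigr)
\]
is solenoidal with $\curl W=\omega_\perp$ in $B^6$. Since $|\nabla K''|+|\Delta K''|\le C(1+|x|)^{-2}$, Step 2 gives $|W|\lesssim|x|^{-1/9}\log^2|x|$. By (F2), $w-W$ defines a holomorphic function in $B^6$. It grows at most logarithmically, so it has a limit $U_\perp(t)$ at infinity. The maximum modulus principle gives $|w-W-U_\perp|\lesssim|x|^{-1}$ for $|x|\ge7$.
\end{proof}

Assume now that $U_\perp=0$. We set
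\[
b=v-\frac{\PP\Phi}{2\pi}\frac x{|x|^2}=\nabla^\perp\psi,\qquad\sigma=\PP|\omega| .
\]
The stream function $\psi$ is single valued, and $|\Delta\psi|=|\omega_0|\le\sigma$. Consider an annulus $\cA=B_{a/4,4\rho}(x_0)\subset B^8$ with $1\le a\le\rho$. Let $y=x-x_0$ and $r=|y|$. Let $\langle\cdot\rangle$ denote the mean over the circle of radius $r$ about $x_0$, and put $\beta(r)=\beta_{x_0}(r)=\langle b\rangle$. With $\cA_j=\cA\cap\{2^j\le r<2^{j+1}\}$ define
\begin{gather*}
\delta^2=\int_\cA(|\nabla b|^2+\sigma^2),\qquad
\delta_*^2=\int_{\{a/2<r<a\}\cup\{\rho<r<2\rho\}}\sigma^2,\qquad
\epsilon_2=\mu\int_\cA\frac{|v-U|}r,\\
\epsilon_1=(1+\delta)\sum_j\Bigl(\norm\sigma_{L^\infty(\cA_j)}+\norm{u-b}_{L^\infty(\T\times\cA_j)}+\norm{\nabla\omega_0}_{L^2(\cA_j)}\Bigr),
\end{gather*}
and $\epsilon=\epsilon_1+\epsilon_2$. The next result takes the place of the two basic velocity estimates for steady flows in \cite{GKR}.

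\begin{prop}\label{prop:ann}
There are absolute constants $c_0,C>0$ with the following property. Let $V=\beta(r_0)\ne0$ for some $r_0\in[a,\rho]$. If $\delta\le c_0|V|$ and $\epsilon\le c_0|V|^2$, then
\begin{equation}\label{BV}
\int_a^\rho|\beta'|\dd r\le C\Bigl(\delta_*+\frac{\delta^2+\epsilon}{|V|}\Bigr).
\end{equation}
Without any smallness assumption,
\begin{equation}\label{osc}
|\beta(\rho)-\beta(a)|\le C(\delta+\sqrt\epsilon).
\end{equation}
\end{prop}

\begin{proof}
To deduce \eqref{osc}, choose $r_0$ such that $|V|$ is maximal. If one of the smallness conditions fails, then $2|V|\le C(\delta+\sqrt\epsilon)$. Otherwise \eqref{BV} applies.

For \eqref{BV} we may assume $|\beta-V|\le|V|/10$ on $[a,\rho]$. Indeed, we can apply the estimate on the maximal interval around $r_0$ where this holds. Since $\delta$ and $\epsilon$ do not increase when the interval shrinks, and $\delta_*\le\delta$, the variation there is at most $|V|/20$ for small $c_0$. So that interval is $[a,\rho]$. After a rotation, $V=|V|e_1$.

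\emph{Step 1: the stream function is almost linear.} Wirtinger's inequality gives
\begin{equation}\label{Wirt}
\int_\cA\frac{|b-\beta(r)|^2}{r^2}\le\delta^2 .
\end{equation}
Let $q=r\partial_r\psi-\psi$, and fix the constant in $\psi$ such that $q$ has mean zero on $\{a/4<r<a\}$. We have $\nabla q=(\nabla^2\psi)y$. Integration by parts along rays yields Hardy's inequality
\[
\int_{a/4}^{4\rho}\frac{q^2}{r^3}\dd r\le\frac{16}{a^2}q^2\Big|_{r=a/4}+\int_{a/4}^{4\rho}|\partial_r^2\psi|^2r\dd r .
\]
With the trace and Poincar\'e inequalities for the first term, we obtain
\begin{equation}\label{Hardy}
\int_\cA\frac{q^2}{r^4}\le C\delta^2 .
\end{equation}
On each annulus $\{R<r<2R\}\subset\cA$, the embedding $W^{2,2}\subset L^\infty$ provides an affine function $A=c+g\cdot y$ with $\norm{\psi-A}_\infty+\norm{\nabla(\psi-A)}_2\le CR\delta$. By (F1), $|g^\perp-V|\le|V|/10+C\delta$. From $q+c=(r\partial_r-1)(\psi-A)$ and \eqref{Hardy} we get $|c|\le CR\delta$. For small $c_0$, the function $h=-\psi/|V|$ therefore satisfies
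\begin{equation}\label{h}
|h-y_2|\le r/8,\qquad\norm{\nabla h}_{L^2(R<r<2R)}\le CR,\qquad\norm{\Delta h}_{L^1(R<r<2R)}\le CR .
\end{equation}

\emph{Step 2: the test function.} Let
\[
H=(h^2+a^2)^{1/2},\qquad\ell=(y_1^2+H^2)^{1/2},\qquad\Theta=\operatorname{arccot}(y_1/H)\in(0,\pi).
\]
By \eqref{h}, $\ell$ is comparable to $r$ on $\cA$. Since $b\cdot\nabla H=0$, we have
\[
-b\cdot\nabla\Theta=\frac{b_1H}{\ell^2},\qquad
|\nabla\Theta|\le C\frac{1+|\nabla h|}r,\qquad
|\Delta\Theta|\le C\frac{1+|\nabla h|^2}{r^2}+C\frac{|\Delta H|}r .
\]
As a function of $h$, $H$ is convex with $|H'|\le1$, and $\Delta H=H'\Delta h+H''|\nabla h|^2$. For a cut-off function $\xi\ge0$ at scale $R$ supported in $\cA$,
\[
\int\xi H''|\nabla h|^2=-\int H'(\xi\Delta h+\nabla\xi\cdot\nabla h)\le CR .
\]
Let $\eta(r)$ be a cut-off function equal to $1$ on $[a,\rho]$ and supported in $(a/2,2\rho)$, and set $\varphi=\eta\Theta\ge0$. The above estimates show that
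\[
\norm{\nabla\varphi}_{L^2(\cA_j)}+\norm{\Delta\varphi}_{L^1(\cA_j)}\le C\quad\text{for all }j .
\]
We test Kato's inequality \eqref{vort} with $\varphi$. The time derivative drops out, and
\[
-\int\sigma\,b\cdot\nabla\varphi\le\int\PP\bigl(|\omega|(u-b)\bigr)\cdot\nabla\varphi+\int\sigma\Delta\varphi\le C\epsilon_1 .
\]
Since $\int\sigma|b||\nabla\eta|\le C|V|\delta_*$, it follows that $\int\sigma\eta\,b_1H\ell^{-2}\le C(|V|\delta_*+\epsilon_1)$. We insert $b_1\ge|V|/2-|b-\beta|$ and use $H\ell^{-2}\le C/r$, \eqref{Wirt} and $|V|H\ge|\psi|$. This gives the key estimate
\begin{equation}\label{key}
\int_{\{a<r<\rho\}}\frac{\sigma|\psi|}{r^2}\le CQ,\qquad Q=|V|\delta_*+\delta^2+\epsilon .
\end{equation}

\emph{Step 3: the circular means.} We use the classical formula $\beta'=\langle\omega_0e_\theta\rangle$, where $e_r=y/r$ and $e_\theta=e_r^\perp$; see \cite{GW}. Since $b\cdot e_\theta=\partial_r\psi=(\psi+q)/r$,
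\[
|\beta\cdot\beta'|\le\Bigl\langle\sigma\Bigl(\frac{|\psi|}r+\frac{|q|}r+|b-\beta|\Bigr)\Bigr\rangle .
\]
By \eqref{Wirt}, \eqref{Hardy} and \eqref{key}, $\int_a^\rho|\beta\cdot\beta'|\dd r\le CQ$.

The other component is treated as in \cite{GW}. We have $\beta^\perp\cdot\beta'=\langle\omega_0\,\beta\cdot e_r\rangle$, and \eqref{J} gives $\langle J\cdot e_r\rangle=-\mu\langle(v-U)\cdot e_\theta\rangle$. Hence
\[
|\beta^\perp\cdot\beta'|\le\bigl\langle\sigma|b-\beta|+\PP(|\omega||u-b|)+|\nabla\omega_0|+\mu|v-U|\bigr\rangle ,
\]
and the integral over $[a,\rho]$ is at most $C(\delta^2+\epsilon)$. As $|\beta|\ge|V|/2$, we obtain \eqref{BV}.
\end{proof}

For $d\ge32$ we call $\cA$ \emph{$d$-remote} if either $x_0=0$ and $a\ge d$, or $|x_0|\ge d$ and $\rho\le|x_0|/8$. Lemma \ref{lem:pre} bounds the sum in $\epsilon_1$ by a geometric series in the first case. In the second case the sum has $O(\log|x_0|)$ terms. Thus
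\begin{equation}\label{remote}
\epsilon_1\lesssim d^{-1/20}\quad\text{for every $d$-remote annulus.}
\end{equation}
The formula for $\beta'$ also gives
\begin{equation}\label{small}
|b(x_0)-\beta_{x_0}(r)|\le r\sup_{B_r(x_0)}\sigma\lesssim r|x_0|^{-1/10}\qquad(r\le1,\ |x_0|\ge8).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Here $\mu=0$. We change the frame as in Remark \ref{rem:frame} with $X'=U_\perp$. By Lemma \ref{lem:pre}, the new field is $v(x+X(t))+o(1)$. Since $\nabla v\in L^2$, the means of its purely periodic part over unit discs tend to zero at infinity. After rescaling we may therefore assume $U_\perp=0$.

For $d$-remote annuli, $\delta$ and $\epsilon$ tend to zero uniformly as $d\to\infty$. By \eqref{osc} with $x_0=0$, the mean $\beta_0(r)$ has a limit $V_\infty$ as $r\to\infty$. Now let $|x_0|\to\infty$. The differences
\[
b(x_0)-\beta_{x_0}(1),\qquad\beta_{x_0}(1)-\beta_{x_0}(|x_0|/8),\qquad\beta_{x_0}(|x_0|/8)-\beta_0(|x_0|)
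\]
tend to zero by \eqref{small}, \eqref{osc} and (F1), respectively. Hence $b\to V_\infty$ uniformly. Finally, $u-b\to0$ by Lemma \ref{lem:pre}.
\end{proof}

\subsection{The asymptotic expansions}

Let $u$ be as in Theorem \ref{thm:exp}, with $R_0=1/2$, and set $u'=u-U$. So far we know that $u'\to0$, without a rate.

\begin{lem}\label{lem:w}
The expansion \eqref{expw} holds. If $u'=O(|x|^{-1/2})$, then $\mathscr R_\perp=O(|x|^{-k-1/2})$. If $\omega=O(|x|^{-\alpha}e^{-\kappa s})$ with $\alpha,\kappa>0$, then $\omega_\perp=O(|x|^{-\alpha-k}e^{-\kappa's})$ for some $\kappa'>0$.
\end{lem}

\begin{proof}
Let $N=\chi\Pp(u'\otimes u')$, so that $|N|\le C\sup_t|u'|\,\sup_t|w|$. We have $L(\chi\omega_\perp)=Q-\curl\Div N$ with a bounded, compactly supported, purely periodic function $Q$. Hence
\[
\chi\omega_\perp=G_\perp*Q-\curl\Div(G_\perp*N).
\]
Let $W=\cK_{2j}*N_{1j}-\cK_{1j}*N_{2j}$. This field is solenoidal in $\R^2$, and $\curl W=-\curl\Div(G_\perp*N)$. For $|x|\ge2R\ge4$, Lemma \ref{lem:per} gives
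\begin{equation}\label{W}
|W(t,x)|\le C\norm N_{L^\infty(\T\times B^R)}+CR^{-3}\norm N_{L^1(\T\times B_R)} .
\end{equation}
The field $w-W-K*(G_\perp*Q)$ tends to zero and has no divergence or curl in $B^5$. Moreover, $G_\perp*Q$ is bounded and decays exponentially. By (F2) and the multipole expansion of $K$, the field $h=w-W$ satisfies
\[
h_1-ih_2=a_1(t)z^{-1}+a_2(t)z^{-2}+O(|z|^{-3})
\]
with bounded $a_1,a_2$. Comparing fluxes, we find $2\pi\operatorname{Re}a_1=\Pp\Phi$.

To show $\operatorname{Im}a_1=0$, let $\varphi_R=\nabla^\perp[\chi(x/R)]$, so that $\norm{\nabla\varphi_R}_1+\norm{\Delta\varphi_R}_1\le C$. By Definition \ref{def}, the time derivative of $\int w\cdot\varphi_R$ is bounded by $C\norm w_{L^\infty(\T\times B^R)}$. This integral has time mean zero, so it tends to zero as $R\to\infty$. Also $|\int W\cdot\varphi_R|\le C\sup_{B^R}|G_\perp*N|\to0$. Thus $h$ has no circulation at infinity, that is, $\operatorname{Im}a_1=0$.

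In particular $h=O(|x|^{-k})$. Let $m(R)=\norm w_{L^\infty(\T\times B^R)}$. From \eqref{W} we get $m(2R)\le CR^{-1}+o(1)m(R)$, so $m(R)\le CR^{-1}$ by (F4). Then $\norm N_{L^1(\T\times B_R)}\le CR$, and the same argument gives $m(R)\le CR^{-k}$. Inserting this into \eqref{W} proves both statements on $\mathscr R_\perp$.

For the vorticity we write $\chi\omega_\perp=G_\perp*Q'-\partial_jG_\perp*\bigl(\chi\Pp(u_j'\omega)\bigr)$, where $Q'$ is bounded with compact support and
\[
\Pp(u'\omega)=(v-U)\omega_\perp+w\omega_0+\Pp(w\omega_\perp).
\]
Let $\kappa'=\min\{\kappa,c/8\}$ with $c$ from Lemma \ref{lem:per}. The function $n(R)=\norm{e^{\kappa's}\omega_\perp}_{L^\infty(\T\times B^R)}$ is bounded. Since $s(x)\le s(y)+2|x-y|$, we obtain $n(2R)\le CR^{-\alpha-k}+o(1)n(R)$, and (F4) applies.
\end{proof}

From now on let $\lambda>0$. The next lemma extends a steady-state estimate from \cite{GW}.

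\begin{lem}\label{lem:34}
We have $\omega=O(|x|^{-3/4})$.
\end{lem}

\begin{proof}
As $u$ is bounded, \eqref{enst} gives $\norm{\nabla\omega}^2_{L^2(\T\times A_R)}\le C/R$. For each large integer $R$ there is thus an integer $n\in[R,2R)$ with
\[
\int_\T\int_{B_{n,n+1}}(\omega^2+R|\nabla\omega|^2)\le C/R .
\]
As a function of the polar angle, $\int_\T\int_n^{n+1}\omega^2\dd r\dd t$ has mean $O(R^{-2})$ and total variation $O(R^{-3/2})$. Hence $\norm\omega_{L^2(\T\times B_{1/2}(x))}\le CR^{-3/4}$ for $|x|=n+\frac12$. By (F3), $|\omega|\le CR^{-3/4}$ on this circle, and then also outside it.
\end{proof}

As in \cite{GS,Sazonov}, the transversal velocity is estimated first. We derive its decay from an elliptic equation for the slope of the mean streamlines. A corresponding equation for steady Euler flows was used by \textsc{Hamel} and \textsc{Nadirashvili} \cite{HN}, and the use of Wirtinger's inequality below follows \textsc{Piccinini} and \textsc{Spagnolo} \cite{PS}.

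\begin{lem}\label{lem:slope}
If $\omega\prec|x|^{-\alpha}$ with $0<\alpha\le1$, then $u_2\prec|x|^{-\alpha}$.
\end{lem}

\begin{proof}
For large $|x|$ let $\tau=v_2/v_1$. Since $\Div v=0$, we have $v\cdot\nabla v=v_1^2\nabla^\perp\tau$. Set
\[
g=\tau-\frac{\omega_0}{v_1^2},\qquad Y=\frac{2\omega_0\nabla v_1}{v_1}-\PP(\omega_\perp w),\qquad Z=v_1^2\nabla g-Y .
\]
Then $Z=v_1^2\nabla\tau+\PP(\omega_\perp w)-\nabla\omega_0$, and $Z^\perp=J^\perp+\frac12\nabla|v|^2$ is a gradient by \eqref{J}. So $Z$ is solenoidal and has zero flux through circles. Fix $0<\nu<\alpha$. Near infinity we have $g\to0$ and $\nabla g\in L^2$. Also $|x|^\nu Y\in L^2$, because $\nabla v\in L^2$ and $w=O(|x|^{-1})$. With $\bar g$ the mean of $g$ over $S_R$,
\[
\int_{B^R}Z\cdot\nabla g=-\int_{S_R}(g-\bar g)Z\cdot n\dd S .
\]
Here the boundary term on a large circle $S_{R'}$ is at most $R'\norm{\nabla g}_{L^2(S_{R'})}\norm Z_{L^2(S_{R'})}$, so it vanishes along a sequence.

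Wirtinger's inequality gives $\int_{S_R}|g-\bar g||\partial_rg|\le\frac R2\int_{S_R}|\nabla g|^2$. Let $E(R)=\int_{B^R}|\nabla g|^2$. Since $v_1\to\lambda$ and $\nu<1$, Young's inequality yields
\[
2\nu E(R)+RE'(R)\le C\int_{B^R}|Y|^2+CR\int_{S_R}|Y|^2\dd S
\]
for large $R$. We multiply by $R^{2\nu-1}$ and integrate to get $E(R)\le CR^{-2\nu}$.

By chaining from infinity, the mean of $g$ over the disc of radius $|x|^{-2}$ about $x$ is $O(|x|^{-\nu}\log|x|)$. The same then holds for $\tau$. As $v$ and $\omega_0$ are bounded, $\tau$ is uniformly $\frac12$-H\"older continuous. Hence $\tau\prec|x|^{-\alpha}$, and $w=O(|x|^{-1})$ completes the proof.
\end{proof}

\begin{lem}\label{lem:barrier}
If $\omega=O(|x|^{-\alpha})$ with $\alpha>0$, then $\omega=O(|x|^{-\alpha}e^{-\kappa s})$ for $0<\kappa<\lambda/2$.
\end{lem}

\begin{proof}
Let $r=|x|$ and $B=r^{-\alpha}e^{-\kappa s}$. We have $\nabla s=(-s,x_2)/r$, $|\nabla s|^2=2s/r$ and $\Delta s=1/r$. Lemmas \ref{lem:34} and \ref{lem:slope} give $|u_2x_2|\le C\sqrt s$. Therefore
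\[
u\cdot\nabla B-\Delta B\ge\frac Br\bigl[\kappa(u_1-2\kappa)s-C\sqrt s-C\bigr].
\]
This is non-negative on $\{r>R,\ s>s_0\}$ for large $R$ and $s_0$. On the boundary of this set we have $|\omega|\le CB$. The maximum principle in (F3), applied to $\pm\omega-CB$, extends the bound to the whole set. For $s\le s_0$ there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
By Lemma \ref{lem:w} it remains to treat $\lambda>0$.

\emph{Step 1: vorticity.} By \eqref{J}, $J$ is solenoidal with zero flux through circles. So the smooth function $(\lambda\partial_1-\Delta)(\chi\omega_0)+\Div(\chi\PP(u'\omega))$ has compact support and integral zero. It is thus the divergence of a $C_0^\infty$ field. Consequently
\[
(\lambda\partial_1-\Delta)(\chi\omega_0)=-\Div g\quad\text{in }\R^2,\qquad g=\PP(u'\omega)\ \text{ for large }|x| .
\]
Suppose that $\omega\prec|x|^{-\alpha}$ with $\frac34\le\alpha\le1$. Then $\omega\in\cW_\alpha$ by Lemma \ref{lem:barrier}, and $u_2\prec|x|^{-\alpha}$ by Lemma \ref{lem:slope}. By (F2) and Lemma \ref{lem:conv}(i),
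\[
v-U=K*(\chi\omega_0)+O(|x|^{-1})\prec|x|^{1/2-\alpha}.
\]
Thus $g_1\in\cW_{2\alpha-1/2}$ and $g_2\in\cW_{2\alpha}$. Moreover,
\[
\chi\omega_0=-\partial_1G_0*g_1-\partial_2G_0*g_2,
\]
since the difference of the two sides tends to zero and its Fourier transform is supported at the origin.

By Lemma \ref{lem:34} we can start with $\alpha=\frac34$. Lemma \ref{lem:conv}(i) gives $\omega_0\prec|x|^{-1}$, and Lemma \ref{lem:w} gives $\omega_\perp=O(|x|^{-7/4})$. So we can repeat the argument with $\alpha=1$. Now Lemma \ref{lem:conv}(i) and (iii) give
\[
\omega_0-\gamma\,\partial_2G_0\prec|x|^{-3/2},\qquad\gamma=-\int g_2 .
\]
In particular $\omega=O(|x|^{-1})$. Lemmas \ref{lem:barrier} and \ref{lem:w} then yield the last two bounds in \eqref{expom}.

\emph{Step 2: the leading term.} Interpolating with the exponential bound, we see that $\omega_0-\gamma\partial_2G_0\in\cW_{3/2}$. This function is the curl of $v-U+\gamma\Gamma_0e_1$. By (F2) and Lemma \ref{lem:conv}(i),
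\begin{equation}\label{lead}
u'+\gamma G_0e_1\prec|x|^{-1}.
\end{equation}
Hence $u'=O(|x|^{-1/2})$, and Lemma \ref{lem:w} gives the bound for $\mathscr R_\perp$.

\emph{Step 3: the Oseen expansion.} Let $\phi=\frac{\PP\Phi}{2\pi}\log|x|$. By cutting off a stream function we obtain a smooth solenoidal field $\tilde v$ on $\R^2$ that equals $v-U-\nabla\phi$ on $B^5$. With $\tilde p=\chi(p_0+\lambda\partial_1\phi)$ and $N=\chi\PP(u'\otimes u')$,
\[
-\Delta\tilde v+\lambda\partial_1\tilde v+\nabla\tilde p+\Div N=\tilde f\in C_0^\infty(\R^2)^2 .
\]
The divergence theorem gives $\int\tilde f=-F$, because $2(\nabla^2\phi)n+\lambda(\partial_1\phi\,n-n_1\nabla\phi)$ has integral zero over circles.

By \eqref{lead}, up to terms $\prec|x|^{-2}$ we have $N_{11}\in\cW_1$, $N_{12}=N_{21}\in\cW_{3/2}$ and $N_{22}=0$. The uniqueness argument of Step 1 gives
\[
\tilde v_i=\Gamma_{0,ij}*\tilde f_j-\partial_l\Gamma_{0,ij}*N_{jl}.
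\]
The only kernel of type I in the last sum acts on $N_{12}$. By Lemma \ref{lem:conv}(i), (ii) and (iv), this sum is $\prec|x|^{-1}$, and $\prec|x|^{-3/2}$ in the sectors $s(x)\ge\vartheta|x|$. The mean value theorem gives the same bounds for $\Gamma_0*\tilde f+\Gamma_0F$. This proves \eqref{expv}. A comparison with \eqref{lead} on the positive $x_1$-axis shows $\gamma=F_1$, which completes the proof of \eqref{expom}.
\end{proof}

\subsection{Existence}

For $\lambda>0$, \eqref{lead} shows that $u-U\in L^4$ near infinity. This is enough for the energy equality.

\begin{lem}\label{lem:energy}
Let $U\in\R^2$, and let $f\in L^2(\T;W^{-1,2}(\R^2))^2$ have compact support. If $u$ is a weak solution to \eqref{NS} in $\R^2$ and $u-U\in L^4(\T\times\R^2)^2$, then $\norm{\nabla u}_2^2=\int_\T\langle f,u-U\rangle\dd t$.
\end{lem}

\begin{proof}
Let $y=u-U$. Let $\Pi_n$ be the spatial Fourier multiplier $\chi(n\xi)-\chi(\xi/n)$. Then $\Pi_ny$ and $\partial_t\Pi_ny$ belong to $L^2(\T;W^{m,2})$ for all $m$, and we can test with $\Pi_n^2y$. The terms with $\partial_t$ and $U\cdot\nabla$ vanish, so
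\[
\norm{\nabla\Pi_ny}_2^2=\int_\T\langle f,\Pi_n^2y\rangle\dd t+\int_\T\int(y\otimes y):\nabla\Pi_n^2y .
\]
We have $\Pi_n^2y\to y$ in $L^4$ and $\nabla\Pi_n^2y\to\nabla y$ in $L^2$. The limit of the last integral is zero by a cut-off argument, since $R^{-1}\int_\T\int_{A_R}|y|^3\le CR^{-1/2}$.
\end{proof}

\begin{rem}\label{rem:drag}
Let $(u,p)$ be a smooth flow past an obstacle with $f=0$ and $u=0$ on $\partial\Omega$, which satisfies \eqref{Dir} and has the limit $U=\lambda e_1\ne0$. Its extension by zero solves \eqref{NS} in $\R^2$ with a force on $\partial\Omega$ of mean total $-F$. Since $u-U=-U$ there, Lemma \ref{lem:energy} gives $\lambda F_1=\norm{\nabla u}_2^2>0$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
By scaling, we may assume that $\R^2\setminus\Omega$ and the spatial support of $f$ lie in $B_{1/2}$. Let $U=0$ in (i) and (ii), and let $U$ be the prescribed vector in (iii). If $\Omega=\R^2$, put $u^*=0$. Otherwise let $u^*$ be a Hopf extension of $u_*$, that is, a smooth solenoidal extension supported in $B_{1/2}$ with $\int|u^*||y||\nabla y|\le\frac12\norm{\nabla y}_2^2$ for all $t$ and $y\in W_0^{1,2}(\Omega)^2$; see \cite[Section IX.4]{GaldiBook}.

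For $0<\mu\le\frac12$ we seek $u=u_\mu=U+u^*+y$, with $y$ solenoidal and zero on $\partial\Omega$, such that
\[
\partial_tu-\Delta u+u\cdot\nabla u+\mu y+\nabla p=f .
\]
With $g=f-\partial_tu^*+\Delta u^*-u^*\cdot\nabla u^*$, the energy identity is
\begin{equation}\label{en}
\frac12\frac{\mathrm d}{\mathrm dt}\norm y_2^2+\norm{\nabla y}_2^2+\mu\norm y_2^2=\int g\cdot y+\int(y\cdot\nabla y)\cdot u^* .
\end{equation}
Because of the damping, the period maps of the Galerkin systems leave a fixed ball of $L^2$ invariant. Brouwer's theorem and the usual limit process give a periodic solution. By two-dimensional regularity theory it is smooth, with $y\in C(\T;W^{2,2}(\Omega))^2$. For odd data we work with odd fields throughout.

Below, norms without a specified domain are taken over $\T\times\Omega$, and constants are independent of $\mu$ and $U$. Set
\[
D=\norm{\nabla y}_2^2,\qquad\Lambda=2+\norm v_{L^\infty(B^8)},\qquad y_\perp=\Pp y,\qquad X=\sup_t\norm{y_\perp(t)}_{L^2(\Omega)} .
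\]
Then $|U|\le\Lambda<\infty$, and $\norm v_{L^4(\Omega\cap B_9)}\le C(\Lambda+\sqrt D)$ by Poincar\'e's inequality.

\emph{Step 1: bounds in terms of $\Lambda$.} We have
\begin{equation}\label{yp}
\partial_ty_\perp+\mu y_\perp+\nabla\Pp p=\Div N+\Pp f-\partial_tu^*,\qquad N=\nabla w-\Pp(u\otimes u).
\end{equation}
Since $\Pp(u\otimes u)=v\otimes w+w\otimes v+\Pp(w\otimes w)$, Ladyzhenskaya's inequality gives
\[
\norm N_2\le C(\Lambda+\sqrt D)(1+X+\sqrt D).
\]
Testing \eqref{yp} with the purely periodic time primitive of $y_\perp$, we find $\norm{y_\perp}_2^2\le C(\norm N_2\sqrt D+X)$. Testing with $y_\perp$ then gives the same bound for $X^2$. Hence $X\le C(\Lambda+D)^2$.

We extend $y_\perp$ by zero and chain from radius $1$ to radius $2+X$. This gives
\[
\norm{y_\perp}_{L^2(\T\times B_1)}\le C+C\sqrt D\log(2+X).
\]
Now \eqref{en} implies $D+\mu\norm y_2^2\le C\Lambda+C\sqrt D\log(\Lambda+D)$, and therefore
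\begin{equation}\label{DL}
D+\mu\norm y_2^2\le C\Lambda,\qquad X\le C\Lambda^2 .
\end{equation}

\emph{Step 2: a bound for $\Lambda$.} By \eqref{DL}, Lemma \ref{lem:pre} and Proposition \ref{prop:ann} apply with $M=C\Lambda^2$, $U_\perp=0$ and $b=v$. Choose $d=C\Lambda^C$ so large that $\epsilon_1\le1$ in \eqref{remote}, and that the bound in \eqref{small} is at most $1$ if $|x_0|\ge d$ or $r=1/d$. For a $d$-remote annulus we have $\delta\le C\sqrt\Lambda$ and
\begin{align}
\epsilon_2&\le C\bigl(\Lambda\mu\log(1/\mu)\bigr)^{1/2}&&\text{if }\rho\le\mu^{-2},\label{e2}\\
|\beta(\rho)-U|&\le C\sqrt{\Lambda\mu}+C\norm{\nabla v}_{L^2(B_{\rho,2\rho}(x_0))}&&\text{if }\rho\ge\mu^{-1}.\label{outer}
\end{align}
Both follow from $\norm y_2^2\le C\Lambda/\mu$, by the Cauchy--Schwarz inequality and (F1). For $r\ge1/\mu$ we use \eqref{outer}, and for $r<1/\mu$ we also use \eqref{osc} with $\rho=1/\mu$. We obtain
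\begin{equation}\label{means}
|\beta_0(r)-U|\le C\sqrt\Lambda\qquad(r\ge d).
\end{equation}

Let $|x_0|\ge d$ and $\rho=\min\{|x_0|/8,1/\mu\}$. Then $|\beta_{x_0}(\rho)-U|\le C\sqrt\Lambda$, either by \eqref{outer} or by \eqref{means} and (F1). Hence $|v(x_0)-U|\le C\sqrt\Lambda$ by \eqref{osc} with $a=1$ and \eqref{small}. If $8\le|x_0|\le d$, chaining gives $|\beta_{x_0}(1/d)-\beta_0(d)|\le C\sqrt D\log d$, and we use \eqref{small} with $r=1/d$. Altogether $\Lambda\le2+|U|+C\sqrt\Lambda\log\Lambda$, so
\begin{equation}\label{Lam}
\Lambda\le C+2|U| .
\end{equation}

\emph{Step 3: the limit $\mu\to0$.} All the above bounds are now uniform in $\mu$. Testing each temporal Fourier mode of \eqref{yp} with the corresponding mode of $y_\perp$ shows that $y_\perp$ is also bounded in $W^{1/2,2}(\T;L^2(\Omega))$. So a subsequence $u_\mu$ converges in $L^2(\T\times(\Omega\cap B_R))$, for every $R$, to a weak solution $u$ with boundary values $u_*$.

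The bounds of Lemma \ref{lem:pre} pass to the limit, so $u$ is a $D$-solution in $B^7$ with $w\to0$. By parabolic H\"older estimates the vorticities converge locally uniformly in $\T\times B^8$. By Theorem \ref{thm:limit}, $u$ tends to a constant $U_0$, which vanishes if $u$ is odd. This proves (i).

\emph{Step 4: identification of $U_0$.} Let $\Omega=\R^2$ and $\bar f=\int_\T\int f$. As in the steady case \cite{GKR}, we compare $U_0-U$ with the Dirichlet integral that is lost at infinity. By \eqref{means} and \eqref{Lam},
\begin{equation}\label{rough}
|U_0-U|\le C(1+|U|)^{1/2}.
\end{equation}
We may assume $U_0\ne0$: in (ii) there is otherwise nothing to prove, and in (iii) this follows from \eqref{rough} for large $\lambda_0$. Theorem \ref{thm:exp} and Lemma \ref{lem:energy} then give $\norm{\nabla u}_2^2=\int_\T\int f\cdot(u-U_0)$. By \eqref{en},
\[
\limsup_{\mu\to0}\norm{\nabla u_\mu}_2^2\le\int_\T\int f\cdot(u-U)=\norm{\nabla u}_2^2+D_*,\qquad D_*=\bar f\cdot(U_0-U).
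\]
Weak lower semicontinuity on $\T\times B_R$ yields
\[
\limsup_{\mu\to0}\norm{\nabla u_\mu}^2_{L^2(\T\times B^R)}\le\norm{\nabla u}^2_{L^2(\T\times B^R)}+D_* .
\]

We apply Proposition \ref{prop:ann} to $u_\mu$ with $x_0=0$ and $r_0=a$. By the pigeonhole principle we can choose $\rho=\rho_\mu\in[\mu^{-1},\mu^{-2}]$ such that $\norm{\nabla u_\mu}_{L^2(\T\times A_\rho)}\to0$. Let first $\mu\to0$ and then $a\to\infty$. Then $V\to U_0$, and $\beta(\rho)\to U$ by \eqref{outer}. We have $\epsilon\to0$ by \eqref{remote} and \eqref{e2}. We have $\delta_*\to0$ by the choice of $\rho$ and the convergence of the vorticities. Finally, $\limsup\delta^2\le3D_*$. Hence \eqref{BV} gives
\begin{equation}\label{final}
|U_0-U|\le\frac{CD_*}{|U_0|}\le\frac{C|\bar f|}{|U_0|}\,|U_0-U|,\qquad\text{provided that }3D_*<c_0^2|U_0|^2 .
\end{equation}

In (ii) we have $D_*=0$, so \eqref{final} gives $U_0=U=0$. In (iii), \eqref{rough} gives $|U_0|\ge|U|/2$ and $D_*\le C|U|^{1/2}$ for large $|U|$. If $\lambda_0$ is large, the condition in \eqref{final} holds and $C|\bar f|/|U_0|<1$. Therefore $U_0=U$.
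\end{proof}

\begin{thebibliography}{99}
\bibitem{Amick} C.~J. Amick. On Leray's problem of steady Navier--Stokes flow past a body in the plane. \emph{Acta Math.} 161 (1988), 71--130.
\bibitem{vB} G. van Baalen. Downstream asymptotics in exterior domains: from stationary wakes to time periodic flows. arXiv:math-ph/0411015.
\bibitem{Eiter} T. Eiter. On the spatially asymptotic structure of time-periodic solutions to the Navier--Stokes equations. arXiv:2005.13268.
\bibitem{EG} T. Eiter and G.~P. Galdi. Spatial decay of the vorticity field of time-periodic viscous flow past a body. \emph{Arch. Ration. Mech. Anal.} 242 (2021), 149--178.
\bibitem{EK} T. Eiter and M. Kyed. Estimates of time-periodic fundamental solutions to the linearized Navier--Stokes equations. \emph{J. Math. Fluid Mech.} 20 (2018), 517--529.
\bibitem{Fujii} M. Fujii. Time-periodic solutions to the Navier--Stokes equations on the whole space including the two-dimensional case. \emph{Ann. Inst. H. Poincar\'e C} 43 (2026), 1043--1077.
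\bibitem{GaldiBook} G.~P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}. 2nd ed., Springer, 2011.
\bibitem{Galdi13a} G.~P. Galdi. Existence and uniqueness of time-periodic solutions to the Navier--Stokes equations in the whole plane. \emph{Discrete Contin. Dyn. Syst. Ser. S} 6 (2013), 1237--1257.
\bibitem{Galdi13b} G.~P. Galdi. On time-periodic flow of a viscous liquid past a moving cylinder. \emph{Arch. Ration. Mech. Anal.} 210 (2013), 451--498.
\bibitem{Galdi16} G.~P. Galdi. On bifurcating time-periodic flow of a Navier--Stokes liquid past a cylinder. \emph{Arch. Ration. Mech. Anal.} 222 (2016), 285--315.
\bibitem{GK} G.~P. Galdi and M. Kyed. Time-periodic solutions to the Navier--Stokes equations in the three-dimensional whole-space with a non-zero drift term: asymptotic profile at spatial infinity. arXiv:1610.00677.
\bibitem{GS} G.~P. Galdi and H. Sohr. On the asymptotic structure of plane steady flow of a viscous fluid in exterior domains. \emph{Arch. Ration. Mech. Anal.} 131 (1995), 101--119.
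\bibitem{GW} D. Gilbarg and H.~F. Weinberger. Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral. \emph{Ann. Scuola Norm. Sup. Pisa} (4) 5 (1978), 381--404.
\bibitem{GKR} J. Guillod, M. Korobkov and X. Ren. Existence and uniqueness for plane stationary Navier--Stokes flows with compactly supported force. \emph{Comm. Math. Phys.} 397 (2023), 729--762.
\bibitem{HN} F. Hamel and N. Nadirashvili. A Liouville theorem for the Euler equations in the plane. \emph{Arch. Ration. Mech. Anal.} 233 (2019), 599--642.
\bibitem{KPR} M. Korobkov, K. Pileckas and R. Russo. On convergence of arbitrary $D$-solution of steady Navier--Stokes system in 2D exterior domains. \emph{Arch. Ration. Mech. Anal.} 233 (2019), 385--407.
\bibitem{KZ} M. Korobkov and Z. Zhuang. Sharp basic velocity estimates for the plane steady Navier--Stokes equations through vorticity. arXiv:2609.30844.
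\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., 1968.
\bibitem{Leray} J. Leray. \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique. \emph{J. Math. Pures Appl.} 12 (1933), 1--82.
\bibitem{PS} L.~C. Piccinini and S. Spagnolo. On the H\"older continuity of solutions of second order elliptic equations in two variables. \emph{Ann. Scuola Norm. Sup. Pisa} (3) 26 (1972), 391--402.
\bibitem{Sazonov} L.~I. Sazonov. On the asymptotic behavior of the solution of the two-dimensional stationary problem of the flow past a body far from it. \emph{Math. Notes} 65 (1999), 202--207.
\bibitem{Serrin} J. Serrin. On the interior regularity of weak solutions of the Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 9 (1962), 187--195.
\bibitem{Smith} D.~R. Smith. Estimates at infinity for stationary solutions of the Navier--Stokes equations in two dimensions. \emph{Arch. Ration. Mech. Anal.} 20 (1965), 341--372.
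\end{thebibliography}

\end{document}
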